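\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\adj}{\operatorname{adj}}

\begin{document}

\title[Absence of eigenvalues at zero Lyapunov exponent]{Absence of Eigenvalues at Zero Lyapunov Exponent: Criterion and Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an analytic one-frequency $SL(2,\C)$ cocycle has positive Lyapunov exponent as soon as one solution, at one phase, is sufficiently concentrated at one continued fraction scale. Consequently, analytic one-frequency Schr\"odinger and non-singular Jacobi operators have no eigenvalue with zero Lyapunov exponent, for any irrational frequency and any phase. For singular Jacobi operators this holds for almost every phase. This proves the critical energy conjecture of Avila, Jitomirskaya and Marx.
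\end{abstract}

\maketitle

\section{Introduction}

An electron in a quasi-periodic medium may be extended or localized, and in one dimension the Lyapunov exponent is the main tool for telling which. The basic model is
\begin{equation}\label{schr}
(H_{V,\alpha,\theta}\psi)_n=\psi_{n+1}+\psi_{n-1}+V(\theta+n\alpha)\psi_n
\end{equation}
on $\ell^2(\Z)$, where $V:\T=\R/\Z\to\R$ is analytic, $\alpha$ is irrational and $\theta\in\T$. We write $L(E)$ for its Lyapunov exponent.

Avila's global theory \cite{A1} divides the spectrum into three regimes. An energy is \emph{supercritical} if $L(E)>0$. It is \emph{subcritical} if the exponent vanishes and still vanishes when the phase is given a small imaginary part. Otherwise it is \emph{critical}. Subcritical energies carry absolutely continuous spectrum \cite{A2}, and supercritical energies typically exhibit Anderson localization \cite{BG}.

The critical energies form a Lebesgue null set, but they can make up the whole spectrum. What remains to be decided is whether they can be eigenvalues. Vanishing of $L(E)$ does not settle this directly, because it only describes solutions on the exponential scale, while an eigenfunction may decay very slowly. The \emph{critical energy conjecture} of Avila, Jitomirskaya and Marx \cite{AJM}, see also the survey \cite{MJ}, predicts that the spectrum on the critical set is purely singular continuous. In this paper we prove it.

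\subsection{Quasi-periodic Schr\"odinger operators}
The question has a long history for the critical almost Mathieu operator, $V(\theta)=2\cos2\pi\theta$. Delyon \cite{D} excluded $\ell^1$ eigenfunctions. Gordon, Jitomirskaya, Last and Simon \cite{GJLS} proved singular continuity for almost every $(\alpha,\theta)$. Avila, Jitomirskaya and Marx \cite{AJM} treated every irrational $\alpha$ and all but countably many $\theta$, and Jitomirskaya \cite{J} covered all phases. These proofs use Aubry duality and the special form of the cosine.

For general $V$, Gordon's argument \cite{G}, in the sharp form of \cite{AYZ}, excludes eigenvalues with $L(E)=0$ when $\alpha$ is exponentially well approximated by rationals. We know of no earlier result covering general analytic $V$ at Diophantine frequencies, even for almost every phase.

\begin{Theorem}\label{T1}
Let $V\in C^\omega(\T,\R)$, let $\alpha$ be irrational and let $L(E)=0$. Then for every $\theta\in\T$, no nonzero solution of $H_{V,\alpha,\theta}\psi=E\psi$ is square summable at $+\infty$.
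\end{Theorem}

\begin{Corollary}\label{C1}
For every $V\in C^\omega(\T,\R)$, every irrational $\alpha$ and every $\theta$, the spectral measures of $H_{V,\alpha,\theta}$ are purely singular continuous on the set of critical energies.
\end{Corollary}

\begin{Remark}
Theorem \ref{T1} also excludes eigenvalues with $L(E)=0$ for the half-line operators, with any boundary condition.
\end{Remark}

\subsection{Quasi-periodic Jacobi operators}
The conjecture was formulated for the larger class
\begin{equation}\label{jac}
(J_\theta\psi)_n=c(\theta+n\alpha)\psi_{n+1}+\overline{c(\theta+(n-1)\alpha)}\psi_{n-1}+V(\theta+n\alpha)\psi_n,
\end{equation}
with $c\in C^\omega(\T,\C)$, $c\not\equiv0$. The operator is \emph{singular} if $c$ has a real zero. Absence of absolutely continuous spectrum on the critical set is known \cite{AJM,MJ}, so here too the issue is eigenvalues. They were excluded for the self-dual extended Harper's model, up to exceptional phases, in \cite{AJM,H}.

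\begin{Theorem}\label{T2}
Let $\alpha$ be irrational. There is a set $\Omega\subset\T$ of full measure such that, for $\theta\in\Omega$ and every $E$ with $L(E)=0$, no nonzero solution of $J_\theta\psi=E\psi$ is square summable at $+\infty$. If the operator is non-singular, one can take $\Omega=\T$.
\end{Theorem}

\subsection{Dimension and transport}
The method is quantitative. Say that $\alpha=[a_1,a_2,\dots]$ has \emph{bounded density} if $\sup_n n^{-1}\sum_{i\le n}a_i<\infty$.

\begin{Theorem}\label{T3}
Let $V\in C^\omega(\T,\R)$ and let $\alpha$ have bounded density. There is $\gamma>0$ such that, for every $\theta$, the spectral measures of $H_{V,\alpha,\theta}$ vanish on all Borel subsets of $\{E:L(E)=0\}$ of zero $\gamma$-dimensional Hausdorff measure.
\end{Theorem}

For the critical almost Mathieu operator, $L$ vanishes on the whole spectrum \cite{BJ}. Thus for these frequencies, including the golden mean, Theorem \ref{T3} and the Guarneri--Combes--Last bound \cite[Theorem 6.1]{L} give power-law transport at every phase. For $p>0$ and large $t$,
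$$
\frac1t\int_0^t\sum_n|n|^p|\langle\delta_n,e^{-isH}\delta_0\rangle|^2ds\ge c_{p,\theta}\,t^{p\gamma}.
$$

\subsection{Criterion of positive Lyapunov exponent}
Ge, You and Zhou \cite{GYZ} derive exponential dynamical localization of an ergodic family from one well-shaped eigenfunction for each phase. Covariance moves this eigenfunction along the orbit, and its shape is read off from a quantitative conjugacy of a cocycle to a constant. We ask, conversely, what a single localized solution forces on the cocycle.

A \emph{solution} of a cocycle $(\alpha,A)$ at the phase $\theta$ is a sequence in $\C^2$ with $u_{n+1}=A(\theta+n\alpha)u_n$. For an interval $I$ of integers put $\|u\|_I^2=\sum_{n\in I}|u_n|^2$.

\begin{Definition}
A solution $u$ is \emph{$(K,q)$-concentrated} if
$$K\|u\|_{[q,Kq)}<\|u\|_{[0,q)}.$$
\end{Definition}

Let $q_n$ be the denominators of the convergents of $\alpha$, and let $S_h=\{|\Im z|\le h\}$.

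\begin{Theorem}\label{T4}
For all $h>0$ and $\Gamma\ge1$ there is an integer $K=K(h,\Gamma)\ge2$ with the following property. Let $\alpha$ be irrational. Let $A$ be a holomorphic $SL(2,\C)$-valued function near $S_h$ with $A(z+1)=\pm A(z)$ and $\|A\|\le\Gamma$ on $S_h$. If for some $\theta\in\R$ and some $n$ there is a $(K,q_n)$-concentrated solution, then
$$L(\alpha,A)\ge\frac1{Kq_n}.$$
\end{Theorem}

\begin{Remark}
The constant $K$ does not depend on $\alpha$ or $n$. A nonzero solution that is square summable at $+\infty$ is $(K,q_n)$-concentrated for all large $n$, however slowly it decays.
\end{Remark}

\subsection{Plan of the proof}
We study the Gram matrix $\sum_{0\le a<T}A_a^*A_a$ of the transfer matrices. This matrix is familiar from subordinacy theory \cite{JL,AJ}. Its determinant is covariant under the rotation and increases with the time interval.

In Section \ref{s3} we show that the cocycle has a large Lyapunov exponent if this determinant increases greatly between times $2T$ and $3T$, at all phases. This takes the place of the avalanche principle \cite{GS1}. In Section \ref{s4} we control the determinants near one well-chosen phase and spread the information by covariance. When $q_nL\le1$, it follows that all the determinants at times comparable to $q_n$ have the same size. No bound on the transfer matrices themselves is asserted.

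Critical cocycles are not almost reducible, so the KAM conjugacies of \cite{GYZ} are unavailable. As in the renormalization of Avila and Krikorian \cite{AK}, we work in a disc of radius about $1/q_n$. If $q_{n+1}\gg q_n$, a matrix factorization conjugates the return map there to an almost constant one (Section \ref{s5}). The conjugacy can lose information, but only near boundedly many points and only to bounded order. A higher-order version of Gordon's argument compensates for this loss. Section \ref{s6} gives the resulting estimates on solutions, and Section \ref{s7} proves the theorems.

\section{Preliminaries}

\subsection{Continued fraction expansion}
We may assume $\alpha\in(0,1)$. Its convergents $p_n/q_n$ are in lowest terms and satisfy
$$
q_{n+1}=a_{n+1}q_n+q_{n-1},\qquad q_{n+2}\ge2q_n,\qquad 0<|q_n\alpha-p_n|<1/q_{n+1}.
$$
Comparison with the rotation by $p_n/q_n$ gives the following fact.
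\begin{itemize}
\item[(D)] For every $x\in\R$, any $q_n$ consecutive integers include an $a$ with $\dist(x+a\alpha,\Z)\le2/q_n$.
\end{itemize}

\subsection{Quasi-periodic cocycles}\label{s22}
To include singular Jacobi operators we allow real poles. Throughout, $A$ is meromorphic near $S_h$, with $\det A=1$ and $A(z+1)=\pm A(z)$. We assume that there are real numbers $z_1,\dots,z_\nu$ such that, with
$$b(z)=\prod_{i=1}^\nu2\sin\pi(z-z_i),$$
the function $bA$ is holomorphic and $\|bA\|\le\Gamma$ on $S_h$. The holomorphic case is $\nu=0$, $b=1$. Put $\mathcal Z=\{z_1,\dots,z_\nu\}+\Z$. Constants $C,c>0$ depend only on $h,\Gamma,\nu$, and any further dependence is shown by subscripts.

Let $A_0=I$ and $A_{a+1}(z)=A(z+a\alpha)A_a(z)$ for $a\in\Z$. For $T\ge1$ let $b_T(z)=\prod_{0\le a<T}b(z+a\alpha)$. Define
$$
L_y=\lim_{n\to\infty}\frac1n\int_0^1\ln\|A_n(x+iy)\|\,dx\ge0,\qquad L(\alpha,A)=L_0.
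$$
We have $\int_0^1\ln|b(x+iy)|dx=\pi\nu|y|$. So the exponent of the holomorphic cocycle $bA$ at height $y$ is $L_y+\pi\nu|y|$. By subharmonicity this is convex in $y$, and it is at most $\ln\Gamma$. Hence
\begin{equation}\label{convex}
L_y\le L_0+C|y|,\qquad |y|\le h.
\end{equation}

Consider now \eqref{jac}, which includes \eqref{schr}. Put $\tilde c(z)=\overline{c(\bar z)}$. If the orbit of $\theta$ avoids the zeros of $c$ and $J_\theta\psi=E\psi$, then the vectors $(\psi_n,\tilde c(\theta+(n-1)\alpha)\psi_{n-1})^t$ form a solution for the matrix
\begin{equation}\label{transfer}
\frac1c\begin{pmatrix}E-V&-1\\ c\tilde c&0\end{pmatrix}.
\end{equation}
The Lyapunov exponent of \eqref{transfer} is $L(E)$. Its determinant $\tilde c/c$ has modulus one on $\R$. In a thin strip it therefore has a nonvanishing holomorphic square root $\sigma$, with $\sigma(z+1)=\pm\sigma(z)$. Dividing \eqref{transfer} by $\sigma$ gives a cocycle $A$ as above, where the $z_i$ are the real zeros of $c$ with multiplicity. This changes neither the exponent nor the norms of solutions at real phases.

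\subsection{Three facts from complex analysis}

\begin{Lemma}\label{zeros}
Let $f$ be holomorphic near $\{|\zeta|\le16\}$, with $f(0)=1$ and $|f|\le C_0$. There are an integer $D\ge1$ and $c_0>0$, depending only on $C_0$, with the following property. The set $Z$ of zeros of $f$ in $\{|\zeta|\le8\}$ has at most $D$ elements, and
$$|f(\zeta)|\ge c_0\min\{1,\dist(\zeta,Z)\}^D,\qquad|\zeta|\le4.$$
\end{Lemma}

\begin{proof}
By Jensen's formula there are at most $D=1+\lceil\log_2C_0\rceil$ such zeros $\zeta_i$, counted with multiplicity. The function $\tilde f=f/\prod(\zeta-\zeta_i)$ satisfies $|\tilde f|\le C_0$ by the maximum principle. Also $|\tilde f(0)|\ge8^{-D}$, and $\tilde f$ has no zero in $\{|\zeta|\le8\}$. Apply Harnack's inequality to $\ln(C_0/|\tilde f|)$.
\end{proof}

The next lemma is proved in the Appendix.

\begin{Lemma}\label{typical}
Let $q\ge q_*:=\max\{32,64/h\}$ and $R,\varepsilon>0$. Let $F$ be a holomorphic vector-valued function near $S_h$ such that $|F|$ is $1$-periodic, $|F|\le e^{Rq}$ on $S_h$ and $\max_\R|F|\ge1$. Then for all $x\in[0,1]$ outside a set of measure at most $\varepsilon$,
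$$|F(z)|\le C_{R,\varepsilon}|F(x)|\quad\text{whenever } |z-x|\le16/q.$$
The constant does not depend on the dimension of the target space.
\end{Lemma}

Finally we recall the classical factorization theorem.

\begin{Theorem}[\cite{WM,GK}]\label{factor}
Let $P$ be a real analytic, positive definite Hermitian matrix function on the boundary of a closed disc $\mathbb D$. There is a matrix function $B$, continuous and invertible on $\mathbb D$ and holomorphic in its interior, with $B^*B=P$ on $\partial\mathbb D$.
\end{Theorem}

\section{Criterion of hyperbolicity}\label{s3}

For a nonempty finite interval $I\subset\Z$ put
$$
P_I(z)=\sum_{a\in I}A_a(z)^*A_a(z),\qquad \Delta_T(z)=\big(\det P_{[0,T)}(z)\big)^{1/2}.
$$
These functions are $1$-periodic, and $\Delta_T\ge1$. A solution at the phase $z$ satisfies $\|u\|_I^2=u_0^*P_I(z)u_0$.

The identity $P_{I+a}(z)=A_a(z)^*P_I(z+a\alpha)A_a(z)$ gives the covariance relation
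\begin{equation}\label{cov}
\det P_{[a,a+T)}(z)=\Delta_T(z+a\alpha)^2.
\end{equation}
Since $P_I$ increases with $I$,
\begin{equation}\label{mono}
\Delta_S(z+a\alpha)\le\Delta_T(z)\qquad\text{if }0\le a\le T-S.
\end{equation}
If $P\ge Q>0$, all eigenvalues of $Q^{-1}P$ are at least one, so each is at most their product. Thus
\begin{equation}\label{forms}
P\ge Q>0\quad\Longrightarrow\quad P\le\frac{\det P}{\det Q}\,Q.
\end{equation}

\begin{Lemma}\label{three}
For $0<y\le h$ and $T\ge1$,
$$
\inf_{x\in\R}\Delta_{3T}(x+iy)\le\sqrt6\,e^{TL_y}\sup_{x\in\R}\Delta_{2T}(x+iy).
$$
\end{Lemma}

\begin{proof}
Let $\kappa=(\inf\Delta_{3T})^2/(6(\sup\Delta_{2T})^2)$. We may assume $\kappa>1$. For nonnegative $2\times2$ matrices put $[P,Q]=\tr(\adj(P)Q)$. This form is symmetric, bilinear and nonnegative, and
$$\det(P+Q)=\det P+\det Q+[P,Q],\qquad [P,P]=2\det P.$$
Fix $z=x+iy$. Write $G_j=P_{[jT,(j+1)T)}(z)$ and $G=G_{j-1}+G_j+G_{j+1}$. By \eqref{cov},
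$$
\tr(G^{-1}G_j)=\frac{[G,G_j]}{\det G}
\le\frac{\det(G_{j-1}+G_j)+\det(G_j+G_{j+1})}{\det G}\le\frac1{3\kappa}.
$$
Hence $3\kappa G_j\le G_{j-1}+G_j+G_{j+1}$ for every $j\in\Z$.

Fix $v\ne0$ and let $m_j=v^*G_jv>0$. Since $\kappa>1$, we get $\max\{m_{j-1},m_{j+1}\}\ge\kappa m_j$ for every $j$. If $m_1\ge\kappa m_0$, induction gives $m_j\ge\kappa^jm_0$ for all $j\ge0$. Otherwise $m_{-j}\ge\kappa^jm_0$ for all $j\ge0$. For almost every $x$, $|a|^{-1}\ln\|A_a(z)\|\to L_y$ as $a\to\pm\infty$. Therefore $\kappa\le e^{2TL_y}$.
\end{proof}

\section{A priori bounds via covariance}\label{s4}

In Sections \ref{s4}--\ref{s6} we fix $n$, write $q=q_n$, and assume
\begin{equation}\label{standing}
q\ge q_*,\qquad qL(\alpha,A)\le1.
\end{equation}

Let $Y_T(z)$ be the $2T\times2$ matrix obtained by stacking $A_0(z),\dots,A_{T-1}(z)$. Let $\omega_T(z)$ be the exterior product of its two columns. Then $Y_T^*Y_T=P_{[0,T)}$ and $|\omega_T|=\Delta_T$.

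The functions $b_T^2$ and $b_T^2\omega_T$ are holomorphic and bounded by $e^{CT}$ on $S_h$. Each has maximum modulus at least one on $\R$, because $\int_0^1\ln|b_T|=0$ and $\Delta_T\ge1$. Apply Lemma \ref{typical} to both functions, for each $T=kq$ with $k\ge1$, taking $\varepsilon=2^{-k-2}$. The exceptional sets have total measure at most $1/2$. Fix $x_*\in[0,1]$ outside all of them. None of these functions vanishes at $x_*$, since it would then vanish identically. Set
$$
z(\zeta)=x_*+\zeta/q,\qquad M_k=\Delta_{kq}(x_*).
$$

\begin{Lemma}\label{profile}
For each $k\ge1$ there are holomorphic functions $f_k,g_k$ near $\{|\zeta|\le16\}$ with $f_k(0)=g_k(0)=1$, such that on this disc $|f_k|,|g_k|\le C_k$ and
\begin{equation}\label{twosided}
C_k^{-1}M_k|f_k(\zeta)|\le\Delta_{kq}(z(\zeta))\le\frac{C_kM_k}{|g_k(\zeta)|}.
\end{equation}
The zeros of $g_k$ are those of $b_{kq}(z(\zeta))$. In particular they are real.
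\end{Lemma}

\begin{proof}
Let $F=b_{kq}^2\omega_{kq}$, so that $\Delta_{kq}=|F|/|b_{kq}|^2$. Take
$$
f_k(\zeta)=\frac{F(x_*)^*F(z(\zeta))}{|F(x_*)|^2},\qquad g_k(\zeta)=\frac{b_{kq}(z(\zeta))^2}{b_{kq}(x_*)^2}.
$$
By the choice of $x_*$ and the Cauchy--Schwarz inequality, $|g_k|\le C_k$ and $|f_k(\zeta)|\le|F(z(\zeta))|/|F(x_*)|\le C_k$. Dividing gives \eqref{twosided}.
\end{proof}

\begin{Proposition}\label{apriori}
For every $k\ge1$ we have $M_k\le C_kM_9$.
\end{Proposition}

\begin{proof}
Fix $m\ge4$ and let $T=mq$. By Lemma \ref{zeros} there is $\eta\in[1,2]$ such that
$$|f_{3m-1}(\xi+i\eta)|\ge c_m,\qquad |g_{2m+1}(\xi+i\eta)|\ge c_m\qquad(-2\le\xi\le2).$$
Put $y=\eta/q$ and let $x\in\R$. By (D) there are $a,a'\in[0,q)$ such that $x+a\alpha$ and $x-a'\alpha$ lie within $2/q$ of $x_*$ modulo one. From \eqref{mono} and \eqref{twosided},
\begin{align*}
\Delta_{3T}(x+iy)&\ge\Delta_{3T-q}(x+a\alpha+iy)\ge c_mM_{3m-1},\\
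\Delta_{2T}(x+iy)&\le\Delta_{2T+q}(x-a'\alpha+iy)\le C_mM_{2m+1}.
\end{align*}
By \eqref{convex} and \eqref{standing}, $TL_y\le Cm$. Lemma \ref{three} now gives $M_{3m-1}\le C_mM_{2m+1}$. The sequence $M_k$ is nondecreasing and $3m-1\ge2m+3$. So $M_{2m+3}\le C_mM_{2m+1}$ for all $m\ge4$, and the claim follows by induction.
\end{proof}

From now on
$$T=9q,\qquad M=M_9,\qquad f=f_9,$$
and $D$ is the integer that Lemma \ref{zeros} assigns to $f$. It depends only on $h,\Gamma,\nu$. Combining Lemmas \ref{zeros} and \ref{profile} with Proposition \ref{apriori}, we obtain for $|\zeta|\le4$ and $0<\rho\le1$:
\begin{align}
\Delta_T(z(\zeta))&\ge cM|f(\zeta)|,\label{lower}\\
\Delta_{kq}(z(\zeta))&\le C_{k,\rho}M\quad\text{if }\dist(\zeta,g_k^{-1}(0))\ge\rho/2.\label{upper}
\end{align}

\section{Local quantitative almost reducibility}\label{s5}

Let $\tau=9q(q\alpha-p_n)$. Then
\begin{equation}\label{tau}
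z(\zeta)+T\alpha\equiv z(\zeta+\tau)\pmod1,\qquad 0<|\tau|<9q/q_{n+1}.
\end{equation}
So in the coordinate $\zeta$ the $T$-th iterate of the cocycle lies over the translation by $\tau$. We abbreviate $Y(\zeta)=Y_T(z(\zeta))$ and $\mathcal A(\zeta)=A_T(z(\zeta))$.

\subsection{The conjugacy}

\begin{Proposition}\label{conj}
Let $0<\rho\le1$ and $r=\rho/2$. Let $\zeta_0\in[-2,2]$ satisfy $\dist(\zeta_0,g_{18}^{-1}(0))\ge\rho$, and assume $|\tau|\le r/8$. There is an invertible matrix function $B$, continuous on $\mathbb D=\{|\zeta-\zeta_0|\le r\}$ and holomorphic inside, such that
$$\Theta(\zeta)=Y(\zeta)B(\zeta)^{-1},\qquad N(\zeta)=B(\zeta+\tau)\mathcal A(\zeta)B(\zeta)^{-1}$$
satisfy
\begin{gather}
c_\rho|f(\zeta)||w|\le|\Theta(\zeta)w|\le|w|\qquad(\zeta\in\mathbb D,\ w\in\C^2),\label{theta}\\
\|N(\zeta)^{\pm1}\|\le C_\rho\qquad(|\zeta-\zeta_0|\le r/2).\label{Nbound}
\end{gather}
\end{Proposition}

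\begin{proof}
The functions $Y$ and $\mathcal A$ have no poles near $\mathbb D$. By \eqref{mono} and \eqref{upper},
\begin{equation}\label{ondisc}
\Delta_T(z(\zeta))\le\Delta_{2T}(z(\zeta))\le C_\rho M,\qquad\zeta\in\mathbb D.
\end{equation}
Apply Theorem \ref{factor} to $Y^*Y$ on $\partial\mathbb D$. On this circle $\Theta$ is an isometry and $|\det B|=\Delta_T$. By the maximum principle, $\|\Theta\|\le1$ and $|\det B|\le C_\rho M$ on $\mathbb D$. By \eqref{lower}, the product of the two singular values of $\Theta$ is
$$\Delta_T(z(\zeta))/|\det B(\zeta)|\ge c_\rho|f(\zeta)|.$$
The larger singular value is at most one, so \eqref{theta} follows.

Now let $|\zeta-\zeta_0|\le3r/4$. At the phase $z(\zeta)$, the quadratic forms of $P_{[0,T)}$ and $P_{[T,2T)}$ are $|Y(\zeta)v|^2$ and $|Y(\zeta+\tau)\mathcal A(\zeta)v|^2$. Both matrices are bounded above by $P_{[0,2T)}$. From \eqref{cov}, \eqref{forms}, \eqref{lower} and \eqref{ondisc} we get
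\begin{align*}
|f(\zeta)|\,|Y(\zeta+\tau)\mathcal A(\zeta)v|&\le C_\rho|Y(\zeta)v|,\\
|f(\zeta+\tau)|\,|Y(\zeta)v|&\le C_\rho|Y(\zeta+\tau)\mathcal A(\zeta)v|.
\end{align*}
Put $v=B(\zeta)^{-1}w$. Then $Y(\zeta)v=\Theta(\zeta)w$ and $Y(\zeta+\tau)\mathcal A(\zeta)v=\Theta(\zeta+\tau)N(\zeta)w$. With \eqref{theta} this gives
$$|f(\zeta)f(\zeta+\tau)|\,\|N(\zeta)^{\pm1}\|\le C_\rho.$$
Let $Z$ be the zero set of $f$ in Lemma \ref{zeros}. The set $Z\cup(Z-\tau)$ has at most $2D$ points. Hence some circle centered at $\zeta_0$, with radius in $[r/2,3r/4]$, has distance at least $r/(32D)$ from it. On that circle $|f(\zeta)f(\zeta+\tau)|\ge c_\rho$. Since $N^{\pm1}$ are holomorphic, the maximum principle yields \eqref{Nbound}.
\end{proof}

\subsection{A higher-order Gordon lemma}
If $\tau$ is small, $N$ changes by only $O(\tau)$ over a bounded number of steps. The Cayley--Hamilton theorem then gives a three-term relation with error $O(\tau)$. This is not enough, because $\Theta$ may shrink vectors by a factor $|\tau|^D$ near the zeros of $f$. A longer relation has a smaller error.

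\begin{Lemma}\label{gordon}
Let $\Theta$ and $N$ be holomorphic near $\{|s|\le r\}$. Suppose that $\Theta$ has two columns, $N$ is an invertible $2\times2$ matrix, $\|\Theta\|\le1$ and $\|N^{\pm1}\|\le R$. Let $D\ge1$, $J=4D+2$ and $w\in\C^2$. Put $U_0=\Theta(0)w$ and
$$U_j(s)=\Theta(js)N((j-1)s)\cdots N(s)N(0)w,\qquad j\ge1.$$
Then for $|s|\le r/J$,
$$|U_0|\le C_{r,R,D}\Big(\sum_{j=1}^J|U_j(s)|+|s|^D|w|\Big).$$
\end{Lemma}

\begin{proof}
Write $N(s)=\sum N_is^i$ and $\Theta(s)=\sum\Theta_is^i$. Let $\chi$ be the characteristic polynomial of $N_0$. Let $\mathsf S$ be the shift $(\mathsf Sx)_j=x_{j+1}$ on vector-valued sequences indexed by $j\ge0$. Let $\mathcal V_m$ denote the sequences annihilated by $\chi(\mathsf S)^m$. This class is preserved by $\mathsf S$ and by multiplication by constant matrices. For any polynomial $p$,
$$p(\mathsf S)(jx_j)=j\,p(\mathsf S)x+\mathsf Sp'(\mathsf S)x.$$
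Taking $p=\chi^{m+1}$ shows that multiplication by $j$ maps $\mathcal V_m$ into $\mathcal V_{m+1}$.

Expand $N((j-1)s)\cdots N(0)w=\sum_kw^{(k)}_js^k$, the product being empty for $j=0$. Comparing coefficients gives
$$(\mathsf S-N_0)w^{(k)}=\sum_{i=1}^kj^iN_iw^{(k-i)}.$$
We claim that $w^{(k)}\in\mathcal V_{2k+1}$. If this holds for smaller indices, the right side lies in $\mathcal V_{2k}$; for $k=0$ it is zero. Now apply $\mathsf S-\adj N_0$ and use
$$(\mathsf S-\adj N_0)(\mathsf S-N_0)=\chi(\mathsf S).$$
This proves the claim. The $k$-th Taylor coefficient of $U_j(s)$ is $\sum_{i=0}^kj^i\Theta_iw_j^{(k-i)}$, so it also lies in $\mathcal V_{2k+1}$.

Write $\chi(X)^{2D+1}=\sum_{j=0}^J\beta_jX^j$. We have shown that the Taylor coefficients of $\sum_{j=0}^J\beta_jU_j(s)$ of order at most $D$ vanish. On $|s|\le r/J$ this function is bounded by $C_{R,D}|w|$. By the Schwarz lemma it is therefore bounded by $C_{r,R,D}|s|^D|w|$. Finally, $|\beta_j|\le C_{R,D}$ and $|\beta_0|=|\det N_0|^{2D+1}\ge R^{-J}$.
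\end{proof}

\section{Estimates on solutions}\label{s6}

Let $u$ be a solution at a real phase $\theta$ whose orbit avoids $\mathcal Z$. Define
$$
\rho_n(\theta,k)=\min\Big\{1,\ q_n\min_{|j|\le kq_n}\dist(\theta+j\alpha,\mathcal Z)\Big\},
$$
with $\rho_n=1$ if $\nu=0$. By (D), choose $a\in[0,q)$ and $\zeta_0\in[-2,2]$ with $\theta-a\alpha\equiv z(\zeta_0)\pmod1$. The description of the zeros in Lemma \ref{profile} gives
\begin{equation}\label{poles}
\dist(\zeta_0,g_k^{-1}(0))\ge\rho_n(\theta,k).
\end{equation}
We keep the assumption \eqref{standing} and treat two arithmetic situations.

\begin{Proposition}\label{slow}
Let $J=4D+2$. For each $0<\rho\le1$ there is $\Lambda_\rho\ge2$ such that, if $q_{n+1}\ge\Lambda_\rho q$ and $\rho_n(\theta,18)\ge\rho$, then
$$\|u\|_{[0,q)}\le C_\rho\|u\|_{[q,\,9(J+1)q)}.$$
\end{Proposition}

\begin{proof}
Let $r=\rho/2$. By \eqref{tau} we can choose $\Lambda_\rho$ so that $|\tau|\le r/(8J)$. By \eqref{poles}, Proposition \ref{conj} applies. Put
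$$I_j=[-a+jT,-a+(j+1)T),\qquad w_j=B(\zeta_0+j\tau)u_{-a+jT},\qquad0\le j\le J.$$
By \eqref{tau},
$$w_{j+1}=\pm N(\zeta_0+j\tau)w_j\quad(j<J),\qquad\|u\|_{I_j}=|\Theta(\zeta_0+j\tau)w_j|.$$
Apply Lemma \ref{gordon} to the fixed functions $\Theta(\zeta_0+\cdot)$ and $N(\zeta_0+\cdot)$ on the disc of radius $r/2$, and evaluate at $s=\tau$. This gives
\begin{equation}\label{rec}
\|u\|_{I_0}\le C_\rho\Big(\sum_{j=1}^J\|u\|_{I_j}+|\tau|^D|w_0|\Big).
\end{equation}

The open discs of radius $|\tau|/2$ centered at $\zeta_0+j\tau$, $1\le j\le D+1$, are disjoint. So one of them contains no zero of $f$. For that $j$, Lemma \ref{zeros}, \eqref{theta} and \eqref{Nbound} give
$$\|u\|_{I_j}\ge c_\rho|\tau|^D|w_j|\ge c'_\rho|\tau|^D|w_0|.$$
Thus the last term in \eqref{rec} is bounded by a constant times the sum. To finish, note that $[0,q)\subset I_0$ and $I_j\subset[q,9(J+1)q)$ for $1\le j\le J$.
\end{proof}

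\begin{Proposition}\label{dense}
There is $K_0=K_0(h,\Gamma,\nu)\ge2$ with the following property. Suppose that $K_0q\le q_m\le(k-11)q$ for some $m,k$, and that $\rho_n(\theta,k)\ge\rho>0$. Then
$$\|u\|_{[0,q)}\le C_{k,\rho}\|u\|_{[q,kq)}.$$
\end{Proposition}

\begin{proof}
Since $f(0)=1$ and $|f|\le C$, we can choose $K_0$ so that $|f(\zeta)|\ge1/2$ for $|\zeta|\le2/K_0$. By (D) at the scale $q_m$, there is $a'\in[q,q+q_m)$ with $\theta+a'\alpha\equiv z(\zeta)$ and $|\zeta|\le2/K_0$. Put
$$I'=[a',a'+T),\qquad I=[-a,-a+kq).$$
Then $I'\subset[q,kq)$ and $I\supset[0,q)\cup I'$. By \eqref{cov}, \eqref{lower}, \eqref{upper} and \eqref{poles},
$$\det P_{I'}(\theta)\ge cM^2,\qquad\det P_I(\theta)\le C_{k,\rho}M^2.$$
Now \eqref{forms} gives $\|u\|_I\le C_{k,\rho}\|u\|_{I'}$.
\end{proof}

\section{Proof of main results}\label{s7}

Let $\ell=2\lceil\log_2K_0\rceil$, so that $q_{n+\ell}\ge K_0q_n$ for every $n$.

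\begin{proof}[Proof of Theorem \ref{T4}]
Here $\nu=0$ and $\rho_n=1$. Let $\Lambda=\Lambda_1$ be given by Proposition \ref{slow}. Suppose that $q_nL(\alpha,A)\le\Lambda^{-\ell}$. We claim that there is $K'=K'(h,\Gamma)$ such that every solution, at every real phase, satisfies
\begin{equation}\label{main}
\|u\|_{[0,q_n)}\le K'\|u\|_{[q_n,K'q_n)}.
\end{equation}
If $q_n<q_*$, this follows from $\|A^{\pm1}\|\le\Gamma$. Otherwise there are two cases.

\emph{Case 1: $q_{n+i+1}<\Lambda q_{n+i}$ for all $0\le i<\ell$.} Then $K_0q_n\le q_{n+\ell}\le\Lambda^\ell q_n$. Proposition \ref{dense}, with $k=\lceil\Lambda^\ell\rceil+11$, gives \eqref{main}.

\emph{Case 2: there is a first $i\in[0,\ell)$ with $q_{n+i+1}\ge\Lambda q_{n+i}$.} Then $q_{n+i}\le\Lambda^\ell q_n$, so \eqref{standing} holds at the scale $q_{n+i}$. Proposition \ref{slow} at that scale gives
$$\|u\|_{[0,q_n)}\le\|u\|_{[0,q_{n+i})}\le C\|u\|_{[q_{n+i},\,9(J+1)q_{n+i})},$$
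which implies \eqref{main}.

Choose an integer $K\ge\max\{K',\Lambda^\ell\}$. If $L(\alpha,A)<1/(Kq_n)$, then \eqref{main} shows that no solution is $(K,q_n)$-concentrated.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
Let $L(E)=0$, and let $A$ be the cocycle constructed in Section \ref{s22}. A nonzero solution $\psi$ that is square summable at $+\infty$ gives a solution $u$ of the cocycle with
\begin{equation}\label{tail}
\|u\|_{[q_n,\infty)}\big/\|u\|_{[0,q_n)}\to0.
\end{equation}
In the non-singular case this contradicts Theorem \ref{T4}, whatever the phase.

In the singular case, define an infinite set $\mathcal N$ of indices as follows. If $q_{n+1}/q_n$ is bounded, $\mathcal N$ contains all indices. Otherwise choose $\mathcal N$ so that $q_{n+1}/q_n\to\infty$ along it. Put
$$\Omega=\Big\{\theta:\ \limsup_{n\in\mathcal N}\rho_n(\theta,k)>0\text{ for every }k\ge1\Big\}.$$
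This set does not depend on $E$, and orbits of its points avoid $\mathcal Z$. For $\rho<1$, the set $\{\theta:\rho_n(\theta,k)<\rho\}$ has measure at most $6k\nu\rho$. By Fatou's lemma, the set where $\rho_n(\theta,k)\to0$ along $\mathcal N$ has measure at most $6k\nu\rho$ for every such $\rho$. Hence $\Omega$ has full measure.

Let $\theta\in\Omega$. If $q_{n+1}/q_n$ is unbounded, Proposition \ref{slow} applies for infinitely many $n\in\mathcal N$ with one fixed $\rho>0$. If it is bounded, fix $k\ge11+\sup_nq_{n+\ell}/q_n$. Then Proposition \ref{dense} applies, with $m=n+\ell$, for infinitely many $n$ and one fixed $\rho>0$. In both cases the ratio in \eqref{tail} is bounded below along a subsequence, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
There are no critical eigenvalues by Theorem \ref{T1}. Avila, Fayad and Krikorian \cite{AFK} proved that, for every irrational $\alpha$ and Lebesgue almost every $E$ with $L(E)=0$, the Schr\"odinger cocycle is analytically conjugate to an $SO(2,\R)$-valued cocycle. The latter is homotopic to a constant, so it is a rotation by an analytic periodic angle $\phi$. Then $L_y=|\Im\int_0^1\phi(x+iy)dx|=0$ for small $y$. Thus the critical set is Lebesgue null and carries no absolutely continuous part.
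\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
The set $\{L=0\}$ lies in the spectrum, so one constant $K$ in Theorem \ref{T4} serves all its energies. Let $u$ be a solution at such an energy with $|u_0|=1$, and put $W(t)=\|u\|^2_{[0,t)}$. Theorem \ref{T4} gives
$$W(Kq_n)\ge(1+K^{-2})W(q_n).$$
Since $q_{n+2}\ge2q_n$, it follows that $W(q_n)\ge ce^{cn}$.

Next apply Theorem \ref{T4} to the reversed cocycle $(-\alpha,A(\cdot-\alpha)^{-1})$. It has the same bounds, exponent and denominators. Starting at time $t+q_n-1$, we obtain
$$\|u\|_{[t,t+q_n)}\le K\|u\|_{[t-(K-1)q_n,\,t)}.$$
So $W(t+q_n)\le(1+K^2)W(t)$ for $t\ge Kq_n$, and hence
$$W(Kq_{n+1})\le(1+K^2)^{Ka_{n+1}}W(Kq_n).$$
Therefore $W(q_n)\le C\exp(C\sum_{i\le n}a_i)$.

Bounded density implies that $\sum_{i\le n}a_i=O(n)$ and that $\ln q_n$ is comparable to $n$. Since $W$ is nondecreasing, there are $\gamma_1,\gamma_2>0$, independent of $\theta$, $E$ and $u$, such that
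$$t^{\gamma_1}\le\|u\|_{[0,t)}\le t^{\gamma_2}\qquad\text{for large }t.$$
We now use \cite[Theorem 1]{DKL}. It states that if all normalized solutions satisfy such bounds on a half-line, for every energy in a bounded set, then the whole-line spectral measures restricted to that set vanish on sets of zero $\gamma$-dimensional Hausdorff measure, where $\gamma=2\gamma_1/(\gamma_1+\gamma_2)$.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{typical}]
The function $\ln|F|$ is subharmonic and at most $Rq$, and it is nonnegative at some point of $[0,1]$. The quantitative Riesz representation \cite[Lemma 2.2]{GS2} gives
$$\ln|F(z)|=\varphi(z)+H(z),\qquad\varphi(z)=\int\ln|z-w|\,d\mu(w),$$
on $(-1,2)\times(-h/2,h/2)$. Here $\mu$ is a positive measure of mass at most $C_Rq$, and $H$ is harmonic with $|\nabla H|\le C_Rq$ on $[-\frac12,\frac32]\times[-\frac h4,\frac h4]$.

Let $r=16/q$, $x\in[0,1]$ and $|z-x|\le r$. Then $|H(z)-H(x)|\le C_R$. It remains to bound $\varphi(z)-\varphi(x)$ from above, and we may assume $\mu\ne0$. Put $w^\sharp=\Re w+i(|\Im w|+r)$ and
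$$
\Phi(t)=\int\ln|t-w^\sharp|\,d\mu(w)\quad(t\in\R),\qquad \mathcal C(z)=\int\frac{d\mu(w)}{z-w^\sharp}.
$$
Since $|z-w|\le|\Re z-w^\sharp|$, we have $\varphi(z)\le\Phi(\Re z)$. On $\R$ we have $\Phi\ge\varphi$ and
$$\int_\R(\Phi-\varphi)\,dt=\pi r\mu(\C)\le C_R.$$
So $\Phi(x)-\varphi(x)\le C_R/\varepsilon$ outside a set of measure $\varepsilon/2$.

The function $\mathcal C$ maps the half-plane $\{\Im z<r\}$ holomorphically into the upper half-plane. By the Schwarz--Pick lemma, $|\mathcal C(t)|\le e|\mathcal C(x)|$ for real $t$ with $|t-x|\le r$. Since $\Phi'=\Re\,\mathcal C$ on $\R$,
$$\Phi(\Re z)-\Phi(x)\le er|\mathcal C(x)|.$$
On $\R$, the function $\Im\,\mathcal C$ is positive with integral $\pi\mu(\C)$, and $\Re\,\mathcal C$ is its Hilbert transform up to sign. Kolmogorov's weak-type inequality gives $|\mathcal C(x)|\le C_Rq/\varepsilon$ outside a set of measure $\varepsilon/2$. Outside the two exceptional sets we conclude that $\varphi(z)-\varphi(x)\le C_R/\varepsilon$.
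\end{proof}

\end{document}
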